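\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conv}[theorem]{Convention}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Pu}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}

\title{Algebraic independence of nonlinear Mahler functions in independent bases}
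\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which solutions of first order algebraic Mahler equations $P(x,f(x),f(x^p))=0$ satisfy an algebraic Mahler equation, of any order, in a base multiplicatively independent from $p$. They are the series algebraic over $\C(x,j(x))$, where $j$ is the modular function. In particular, no transcendental solution of $f(x^p)=R(x,f(x))$ with $R$ rational has this property. Leaving aside the modular solutions and the equations coming from M\"obius transformations and one-dimensional groups, we show that pairwise independent solutions are algebraically independent over the field generated by all solutions of all algebraic Mahler equations in all such bases. We illustrate this with the equations $f(x)=x+f(x)^2+f(x^p)$.
\end{abstract}
\maketitle

\section{Introduction}

A power series which is tied to its transform under $x\mapsto x^2$ has no evident reason to be tied to its transform under $x\mapsto x^3$, and one expects the two kinds of relation to exclude each other. There are exceptions. If $f$ is an algebraic function, then so is every $f(x^n)$. More interestingly, the modular function $j(x)=x^{-1}+744+196884x+\cdots$ is transcendental, and yet $\Phi_n(j(x),j(x^n))=0$ for every $n$, where $\Phi_n$ is the classical modular polynomial.

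By an \emph{algebraic Mahler equation in base $q$} we mean a nontrivial polynomial relation
\[
Q\bigl(x,f(x),f(x^q),\ldots,f(x^{q^n})\bigr)=0 .
\]
Let $p$ and $q$ be multiplicatively independent integers. For linear equations the expectation above was a conjecture of Loxton and van der Poorten. Adamczewski and Bell~\cite{AB} proved that a power series satisfying linear equations in both bases is rational, and Sch\"afke and Singer~\cite{SS} gave a second proof. Adamczewski, Dreyfus, Hardouin, and Wibmer~\cite{ADHW} showed that the equation in base $q$ may be allowed to be nonlinear. Linear equations in more than two bases are treated by Adamczewski and Faverjon~\cite{AF}.

Less is known when neither equation is linear. Zannier~\cite{Za} proved that a transcendental series cannot satisfy equations $f(x^p)=P(x,f(x))$ and $f(x^q)=Q(x,f(x))$ of polynomial type. The strongest published result we know is due to Medvedev, Nguyen, and Scanlon~\cite{MNS}. Suppose that $f(x^p)=P(f(x))$, where $P$ is a polynomial of degree at least two whose coefficients are algebraic functions, and that $P$ is not conjugate to a monomial or to plus or minus a Chebyshev polynomial. They show that $f$, if transcendental, is algebraically independent from the solutions of algebraic Mahler equations in base $q$. Their proof rests on Ritt's theory of polynomial decompositions. It leaves open the case of rational functions, the case of implicit equations, and the case of more than two bases.

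Here we settle the problem of two bases for every first order equation $P(x,f(x),f(x^p))=0$. If such an $f$ satisfies an algebraic Mahler equation of any order in base $q$, then it is algebraic over $\C(x,j)$ (Theorem~\ref{thm:two}). Outside of a short list of exceptional equations we prove much more. Any finite set of pairwise independent solutions which are not modular is algebraically independent over the field generated by the solutions of \emph{all} algebraic Mahler equations in \emph{all} bases independent from $p$ (Theorem~\ref{thm:main}).

Our starting point is an idea of Li and Scanlon~\cite{LS}. They study the difference equations satisfied by a solution of a differential system $X$ as differential equations on products $X\times X^\sigma\times\cdots\times X^{\sigma^r}$. When $X$ is disintegrated, all such equations come from relations between two factors. We put the Mahler operator in base $p$ in place of the derivation, and the whole group of substitutions $x\mapsto x^r$ in place of their automorphism. Each transform $f(x^r)$ again satisfies a first order equation in base $p$, and a relation with series in other bases forces a relation among these transforms. Three possibilities arise.
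\begin{itemize}
\item The transforms $f(x^r)$, taken modulo the powers of $p$, are independent. This is the general case.
\item Two of them are dependent. Two commuting correspondences then act on one curve, and we show that they are \'etale for an orbifold structure. The hyperbolic orbifolds lead to $j$.
\item The equation is \emph{exceptional}: it comes from a M\"obius transformation or from a one-dimensional algebraic group. We reduce these equations to linear ones.
\end{itemize}

The second case extends the link between commuting rational maps and orbifolds which underlies the theorem of Ritt~\cite{Ri,Er}. Our treatment uses the tidy subgroups of Willis~\cite{Wi}, whose relevance to difference fields was noticed by Chatzidakis and Hrushovski~\cite{CH2}. The probabilistic argument is modeled on the Hopf argument and on the higher rank method of Katok and Spatzier~\cite{KS}. The passage from \'etale correspondences to arithmetic groups follows Mochizuki~\cite{Mo}. A characterization of modular functions by infinitely many modular equations of the classical shape was given by Cummins and Gannon~\cite{CG}.

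Section~\ref{sec:background} collects the background. Section~\ref{sec:independence} proves Theorem~\ref{thm:main} from a proposition which is established in Section~\ref{sec:commuting}. Examples appear in Section~\ref{sec:examples} and the exceptional equations in Section~\ref{sec:exceptional}.

\section{Background on Mahler equations and correspondences}
\label{sec:background}

\begin{conv}
We write $\Pu=\bigcup_N\C((x^{1/N}))$ and $K_0=\bigcup_N\C(x^{1/N})$, and $K$ is the algebraic closure of $K_0$ in $\Pu$. For $r\in\Q_{>0}$ the automorphism $\sigma_r$ of $\Pu$ is given by $x\mapsto x^r$. If $r\neq1$, then its fixed field is $\C$. A \emph{base} is an integer at least two, and independence of bases means multiplicative independence. We fix a base $p$ and put $\sigma=\sigma_p$.
\end{conv}

A series is \emph{$q$-algebraic} if it satisfies an algebraic Mahler equation in base $q$, that is, if its transforms under the powers of $\sigma_q$ generate a field of finite transcendence degree over $K$. The $q$-algebraic series form an algebraically closed field stable under every $\sigma_r$ and under $d/dx$.

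\begin{definition}
A \emph{$\sigma$-curve} is an algebraically closed field $\Omega$ of transcendence degree one over $K$ with an automorphism extending $\sigma|_K$. A \emph{function field} in $\Omega$ is a finitely generated extension of $K$ other than $K$. An automorphism of $\Omega$ preserving $K$ is \emph{finitary} if it stabilizes some function field. An \emph{eigenform} is a nonzero differential form $\omega$ of $\Omega$ over $K$ with $\sigma\omega\in K\omega$.

A series $f\in\Pu\smallsetminus K$ is \emph{of first order} in base $p$ if $\Omega_f:=K(f)^{\alg}$ is stable under $\sigma$. It is \emph{modular} if $\Omega_f=\Omega_j$.
\end{definition}

\begin{definition}
\label{def:exceptional}
A $\sigma$-curve $\Omega\subseteq\Pu$ is \emph{exceptional} if one of the following holds.
\begin{itemize}
\item[(E1)] Some $g\in\Omega\smallsetminus K$ satisfies $\sigma g=(Ag+B)/(Cg+D)$ with $A,B,C,D\in K$.
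\item[(E2)] There are a group $H$, either $\Gm$ or an elliptic curve over $\C$, and a point $g\in H(\Omega)\smallsetminus H(K)$ with $k\,\sigma g=\phi(g)+c$, where $k\geq1$, $\phi\colon H\to H$ is an isogeny, and $c\in H(K)$.
\end{itemize}
We call $f$ exceptional if $\Omega_f$ is.
\end{definition}

For $t\in\C$ let $w_t$ be the valuation on $K_0$ obtained by substituting $e^{sT}$ for $x^s$ and taking the order at $T=t$. Then $w_t\circ\sigma_r=w_{rt}$. The next lemma is well known.

\begin{lemma}
\label{lem:base}
Let $k\subseteq K$ be a finite extension of $K_0$. If $k$ is unramified above $w_t$ for all $t\neq0$, or if $\sigma k=k$, then $k=K_0$.
\end{lemma}
\begin{proof}
The extension comes from a cover of the line with coordinate $x^{1/N}$ for some $N$. The set $Z$ of those $t$ above which it ramifies is therefore closed, discrete, and periodic. If $\sigma k=k$, then $Z$ is stable under division by $p$. So under either hypothesis $Z\subseteq\{0\}$, whence $Z=\varnothing$. An unramified cover of $\Gm$ is given by a root of the coordinate.
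\end{proof}

\subsection{Tidy fields}

\begin{fact}[{\cite[Sections 5 and 6]{Wi}}]
\label{fact:willis}
Let a finitely generated abelian group $\Lambda$ act by continuous automorphisms on a totally disconnected locally compact group. There are a compact open subgroup $U$, finitely many homomorphisms $\rho_i\colon\Lambda\to\Z$, and integers $t_i>1$ such that
$[\alpha U:\alpha U\cap U]=\prod_i t_i^{\max(\rho_i(\alpha),0)}$ for all $\alpha\in\Lambda$.
\end{fact}

Let $\Omega$ be algebraically closed of finite transcendence degree over a field $F$ of characteristic zero, and let $\Lambda$ act on $\Omega$ preserving $F$. The group $\Aut(\Omega/F)$ is totally disconnected and locally compact. Its compact open subgroups are the groups $\Gal(\Omega/L)$ with $L/F$ finitely generated and $\Omega/L$ algebraic~\cite[Section 6.3]{Sh}. We write $\Lambda$ additively and put $L_\alpha=\alpha L$. For $S\subseteq\Lambda$ let $L_S$ be the compositum of the $L_\alpha$ with $\alpha\in S$. After changing the signs of the $\rho_i$, Fact~\ref{fact:willis} provides a field $L$, which we call \emph{tidy}, such that
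\begin{equation}
\label{eq:tidy}
d(\alpha):=[LL_\alpha:L]=\prod_i t_i^{\max(\rho_i(\alpha),0)} .
\end{equation}
Note that $\Delta(\alpha):=d(\alpha)/d(-\alpha)$ is a homomorphism.

If $L$ and $M$ are function fields in a $\sigma$-curve, then
\begin{equation}
\label{eq:compare}
[M\,\sigma^nM:M]\leq[LM:L]\,[LM:M]\,[L\,\sigma^nL:L].
\end{equation}
Applying \eqref{eq:tidy} to the group generated by $\sigma$, we see that $\sigma$ is finitary if and only if the degrees $[L\,\sigma^nL:L]$, $n\in\Z$, are bounded for one, and hence for every, $L$.

Suppose now that $\Lambda\cong\Z^2$. Choose a finite set of vectors $a_1,\ldots,a_J\in\Lambda$, listed in cyclic order and stable under negation, such that consecutive vectors form a basis and no $\rho_i$ changes sign on $\N a_l+\N a_{l+1}$. We call these vectors \emph{rays} and these monoids \emph{cones}.

\begin{lemma}
\label{lem:convex}
Let $L$ be tidy. If $\beta-\alpha$ and $\gamma-\beta$ lie in one cone, then $L_\beta\subseteq L_\alpha L_\gamma$, and $L_\alpha L_\beta$ and $L_\beta L_\gamma$ are linearly disjoint over $L_\beta$. For each cone $\cC$ the fields $L_\cC$ and $L_{-\cC}$ are linearly disjoint over $L$ and generate $L_\Lambda$.
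\end{lemma}
\begin{proof}
We have
\[
d(\gamma-\alpha)\leq[L_\alpha L_\beta L_\gamma:L_\alpha]\leq d(\beta-\alpha)\,d(\gamma-\beta)=d(\gamma-\alpha).
\]
Equality throughout gives the first assertion. For the second, apply it to the triples $(-\gamma,0,\gamma)$ and $(-\gamma,\beta,\gamma)$ with $\gamma$ far inside $\cC$.
\end{proof}

\subsection{Recognizing exceptional equations}

\begin{lemma}
\label{lem:hyperbolic}
Suppose that $\sigma_r$, with $r\neq1$, stabilizes a function field $M\subseteq\Pu$ of genus $g$ and a finite set $S$ of its places. Then $2-2g-|S|\geq0$.
\end{lemma}
\begin{proof}
Suppose not. The moduli point of the marked curve is fixed by $\sigma_r$, so it is defined over $\C$. Thus $M=KM^0$ for a function field $M^0$ over $\C$, and $S$ comes from $M^0$. On $M$, the map $\sigma_r$ differs from the automorphism acting by $\sigma_r$ on $K$ and trivially on $M^0$ by an automorphism of the marked curve. The latter automorphisms form a finite group and are defined over $\C$. So a power of $\sigma_r$ fixes $M^0$ pointwise, which is impossible in $\Pu$.
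\end{proof}

\begin{fact}[{\cite[Theorem 2.1 and Proposition 3.3]{NPT}; see also \cite{HI}}]
\label{fact:forms}
Let $\omega$ be a nonzero rational form on a curve over an algebraically closed field of characteristic zero. Either $\omega$ is the pullback of an invariant form on $\mathbb G_a$, $\Gm$, or an elliptic curve, or there is a least subfield of the function field from which $\omega$ is pulled back.
\end{fact}

\begin{lemma}
\label{lem:recognize}
Let $\Omega\subseteq\Pu$ be a $\sigma$-curve. If $\sigma$ is finitary on $\Omega$, or if $\Omega$ has an eigenform, then $\Omega$ is exceptional.
\end{lemma}
\begin{proof}
A $\sigma$-stable function field has genus at most one by Lemma~\ref{lem:hyperbolic}. In genus zero we get (E1). In genus one the regular form is an eigenform. If an eigenform $\omega$ is not pulled back from a group, then the least field given by Fact~\ref{fact:forms} depends only on $K\omega$, so it is $\sigma$-stable and we return to these two cases.

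We may thus assume that there is an eigenform $g^*\omega_H$, where $\omega_H$ is invariant on a one-dimensional group $H$ over $K$ and $g\in H(\Omega)$. If $H=\mathbb G_a$, then (E1) holds. Otherwise, a nonzero invariant form on $H\times H^\sigma$ vanishes on the locus of $(g,\sigma g)$. This curve is therefore a translate of a subgroup, and (E2) follows provided that $H$ is defined over $\C$.

If $H$ is elliptic with invariant $\iota$, then $\Phi_n(\iota,\sigma\iota)=0$ for some $n$. Suppose that $\iota\notin\C$. Since $\Phi_n$ is irreducible and has equal degrees in its two variables, $\iota$ and $\sigma\iota$ have the same degree on any complex curve carrying both. But $\deg\sigma\iota=p\deg\iota$. Hence $\iota\in\C$.
\end{proof}

\section{Independence for non-exceptional equations}
\label{sec:independence}

Let $\cQ_p\subseteq\Pu$ be the algebraic closure of the field generated by all series which are $q$-algebraic for some base $q$ independent from $p$. This section is devoted to the following result.

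\begin{theorem}
\label{thm:main}
Let $f_1,\ldots,f_n$ be of first order in base $p$ and neither exceptional nor modular. If they are pairwise algebraically independent over $\C(x)$, then they are algebraically independent over $\cQ_p$.
\end{theorem}

The proof needs a lemma and a proposition. The lemma is a form of the trichotomy for difference fields~\cite{CH} which can be proved directly in dimension one.

\begin{lemma}
\label{lem:disintegration}
Let $\Omega_0,\ldots,\Omega_n$ be $\sigma$-curves in a common algebraically closed difference field, where $n\geq1$. Let $f_i\in\Omega_i\smallsetminus K$ be algebraically dependent over $K$, with every proper subfamily independent. Put $\cJ_i=d(\sigma f_i)/df_i\in\Omega_i$.
\begin{enumerate}
\item Some nonzero $\kappa\in K(f_0,\ldots,f_n)^{\alg}$ satisfies $\sigma(\kappa)\cJ_0=\kappa\cJ_1$.
\item If $n\geq2$, then $\sigma$ is finitary on $\Omega_0$ or $\Omega_0$ has an eigenform.
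\end{enumerate}
\end{lemma}
\begin{proof}
Up to a scalar there is one linear relation $\sum\kappa_i\,df_i=0$, and no $\kappa_i$ is zero. Applying $\sigma$ shows that $(\sigma(\kappa_i)\cJ_i)_i$ is proportional to $(\kappa_i)_i$. So $\kappa=\kappa_0/\kappa_1$ satisfies (1).

Let $n\geq2$ and $K'=K(f_1,\ldots,f_{n-1})^{\alg}$. Then $\cJ_1\in K'$ and $\kappa\in K'(f_0)^{\alg}$. Let $\partial_0,\ldots,\partial_{n-1}$ be the partial derivatives with respect to $f_0,\ldots,f_{n-1}$, so that $\partial_i\sigma=\cJ_i\,\sigma\partial_i$. Put $h_i=\partial_i\kappa/\kappa$. For $i\geq1$, part (1) gives
\[
\cJ_i\,\sigma h_i=h_i+\partial_i\cJ_1/\cJ_1 .
\]

Suppose that $h_i\notin K'$ for some $i\geq1$. Then $K'(h_i)$ is $\sigma$-stable. By \eqref{eq:compare} over $K'$, the degrees $[K'L\,\sigma^kL:K'L]$ are bounded for $L=K(f_0)$. They equal $[L\,\sigma^kL:L]$, because $K'$ and $\Omega_0$ are linearly disjoint over $K$. Thus $\sigma$ is finitary on $\Omega_0$.

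Otherwise $\partial_ih_0=\partial_0h_i=0$ for all $i\geq1$, so $h_0\in\Omega_0$. Specializing $f_1,\ldots,f_{n-1}$ to a general point over $K$ turns $\kappa$ into some $\varphi\in\Omega_0^\times$ with $\partial_0\varphi=h_0\varphi$. Then $\kappa/\varphi\in K'$, and (1) gives $\sigma(\varphi)\cJ_0/\varphi\in K'\cap\Omega_0=K$. Hence $\varphi\,df_0$ is an eigenform.
\end{proof}

Together with Lemma~\ref{lem:recognize}, this shows that \emph{pairwise independent copies of non-exceptional $\sigma$-curves are independent}. It remains to understand relations between two transforms.

\begin{prop}
\label{prop:binary}
Let $\Omega\subseteq\Pu$ be a $\sigma$-curve which is stable under $\sigma_r$, where $r\in\Q_{>0}$ is multiplicatively independent from $p$. Then $\Omega$ is exceptional or $\Omega=\Omega_j$.
\end{prop}

We prove this in Section~\ref{sec:commuting}. Granting it, we return to the theorem.

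\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show that $f=f_1$ does not lie in $\cQ_p$. Suppose that $f$ is algebraic over $K(g_1,\ldots,g_s)$, where $g_i$ is $q_i$-algebraic and $q_i$ is independent from $p$. Let $c$ bound the transcendence degree over $K$ of the $\sigma_{q_i}$-orbit of each $g_i$, and take $N>sc$. Choose positive integers $M_1,\ldots,M_s$ such that the $N^s$ numbers
\[
r=q_1^{k_1M_1}\cdots q_s^{k_sM_s}\qquad(0\leq k_i<N)
\]
are distinct modulo the rational powers of $p$. This can be done one $M_i$ at a time, since only finitely many values fail at each step.

For fixed $i$, the series $\sigma_rg_i$ lie in $N^{s-1}$ orbits of $\sigma_{q_i}$. So all the $\sigma_rg_i$ together have transcendence degree at most $scN^{s-1}<N^s$. The $N^s$ series $\sigma_rf$ are algebraic over them, and hence are dependent over $K$. Each $\sigma_r\Omega_f$ is a non-exceptional $\sigma$-curve, so two of these curves coincide. Thus $\Omega_f$ is stable under $\sigma_{r'/r}$, where $r'/r$ is independent from $p$. This contradicts Proposition~\ref{prop:binary}. In the same way, no $f_i$ lies in $\cQ_p$.

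Now suppose that $f_1,\ldots,f_n$ satisfy a relation over $\cQ_p$, whose coefficients have transcendence degree $e$ over $K$. The field $\cQ_p$ is algebraically closed and $\sigma$-stable. Hence the tensor product over $\cQ_p$ of $e+1$ copies of $\cQ_p(f_1,\ldots,f_n)^{\alg}$ is a domain on which $\sigma$ acts. Extend $\sigma$ to an algebraic closure of its fraction field. There the $n(e+1)$ copies of the $f_i$ have transcendence degree over $K$ at most
\[
e+(e+1)(n-1)<n(e+1).
\]
Yet they are pairwise independent over $K$. Within one factor this is our hypothesis, and across factors it holds because $f_i\notin\cQ_p$. This contradicts Lemmas~\ref{lem:disintegration} and~\ref{lem:recognize}.
\end{proof}

\begin{cor}
\label{cor:many}
Let $p_1,\ldots,p_s$ be pairwise independent bases. For each $i$ let $f_i$ be of first order in base $p_i$ and neither exceptional in that base nor modular. Then $f_1,\ldots,f_s$ are algebraically independent over $\C(x)$.
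\end{cor}
\begin{proof}
The field $\cQ_{p_i}$ contains $f_k$ for $k\neq i$, but does not contain $f_i$.
\end{proof}

\section{Two commuting operators on one curve}
\label{sec:commuting}

Let $\Omega$ be algebraically closed of transcendence degree one over $K$. Places are taken over $K$. An \emph{orbifold} is a function field $L$ together with a function $m$ from its places to $\Z_{>0}\cup\{\infty\}$ which equals $1$ at all but finitely many places. Its Euler characteristic is
\[
\chi=2-2g(L)-\sum_y\bigl(1-1/m(y)\bigr).
\]
For a place $v$ of $\Omega$, the stabilizer of $v$ in $\Gal(\Omega/L)$ is the inertia group, isomorphic to $\widehat\Z$. Consider its subgroup of index $m(v|_L)$, understood to be trivial if $m(v|_L)=\infty$. Two orbifolds $(L,m)$ and $(M,m')$ are \emph{commensurable} if these subgroups agree for every $v$. Equivalently, at each place of $LM$, with ramification indices $e$ over $L$ and $e'$ over $M$, we have $m/e=m'/e'\in\Z_{>0}\cup\{\infty\}$. That is, the two orbifolds have a common finite \'etale cover with function field $LM$. An orbifold is \emph{invariant} under $\Lambda$ if it is commensurable with all of its transforms.

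\begin{theorem}
\label{thm:orbifold}
Let $\Lambda\cong\Z^2$ act on $\Omega$ preserving $K$, and suppose that no nonzero element is finitary. Then every tidy function field $L$ carries an invariant orbifold structure.
\end{theorem}

\subsection{Measures on places}

Let $C$ be the set of places of $L$. Given a place $v$ of $\Omega$ and $\alpha\in\Lambda$, let $y_\alpha\in C$ be the place which $\alpha$ carries to $v|_{L_\alpha}$, and let $I_\alpha$ be the inertia group of $v$ over $L_\alpha$. Put $I_S=\bigcap_{\alpha\in S}I_\alpha$. If $0\in S$, then $[I_0:I_S]$ is the ramification index of $v$ in $L_S/L$. We regard infinite indices as equal to $\infty$.

Each fiber of the map $v\mapsto y_\alpha$ is an orbit of $\Gal(\Omega/L_\alpha)$. Let $\mu_\alpha$ be the measure which restricts on every fiber to the invariant probability measure. A place of $LL_\alpha$, with ramification indices $e$ over $L$ and $e'$ over $L_\alpha$, has mass $e/d(\alpha)$ for $\mu_0$ and mass $e'/d(-\alpha)$ for $\mu_\alpha$. Above it the two measures are proportional, so
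\begin{equation}
\label{eq:RN}
\frac{d\mu_0}{d\mu_\alpha}=\frac{e}{e'}\,\Delta(\alpha)^{-1}.
\end{equation}
In particular, all the $\mu_\alpha$ have the same null sets.

If two extensions of $L_\beta$ are linearly disjoint, then the restrictions of $v$ to them are independent random variables on each fiber of $y_\beta$, for the measure $\mu_\beta$. Indeed, for finite extensions $\Gal(\Omega/L_\beta)$ acts transitively on pairs of embeddings, and the general case follows by passing to the limit.

Define a matrix indexed by $C$ by
\[
T_\alpha(y,y')=\int_{\{y_0=y,\ y_\alpha=y'\}}\sqrt{d\mu_0\,d\mu_\alpha}.
\]
Its rows and columns have finite support, and its transpose is $T_{-\alpha}$. By the Cauchy--Schwarz inequality it has norm at most one on $\ell^2(C)$. Let $\alpha_1,\ldots,\alpha_k$ lie in one cone and have partial sums $\beta_0=0,\beta_1,\ldots,\beta_k$. Then
\begin{equation}
\label{eq:chain}
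\int_{\{y_{\beta_i}=z_i\text{ for all }i\}}\sqrt{d\mu_0\,d\mu_{\beta_k}}=\prod_{i=1}^kT_{\alpha_i}(z_{i-1},z_i).
\end{equation}
To see this, take densities with respect to $\mu_{\beta_1}$. The integrand becomes a function of $v|_{LL_{\beta_1}}$ times a function of $v|_{L_{\beta_1}L_{\beta_k}}$. These are independent by Lemma~\ref{lem:convex}, and we conclude by induction. In particular, $T_\alpha T_\beta=T_{\alpha+\beta}$ when $\alpha$ and $\beta$ lie in one cone.

Let $a$ be a ray with $\Delta(a)=1$. Call a finitely supported function $\phi\geq0$ on $C$ \emph{$a$-fixed} if $\phi(y_0)^2\mu_0=\phi(y_a)^2\mu_a$. By the case of equality in the Cauchy--Schwarz inequality, this is equivalent to each of the conditions
\[
\langle\phi,T_a\phi\rangle=\|\phi\|^2,\qquad T_a\phi=\phi,\qquad T_{-a}\phi=\phi .
\]
By \eqref{eq:RN}, it also says that the real divisor $D=\sum\phi(y)^2[y]$ and its transform $aD$ have the same pullback to $LL_a$. Let $E$ be the union of the supports of the $a$-fixed functions, over all rays $a$ with $\Delta(a)=1$. The use of differentials in the next proof is adapted from work of Krishnamoorthy~\cite{Kr} and Bella\"iche~\cite{Be} on finite invariant sets of correspondences.

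\begin{lemma}
\label{lem:E}
The set $E$ is finite. For every $v$ and $\alpha$, we have $y_0\in E$ if and only if $y_\alpha\in E$.
\end{lemma}
\begin{proof}
Fix $a$. The support of an $a$-fixed function is a union of classes for the equivalence relation generated by $y_0\sim y_a$, and its restriction to each class is $a$-fixed. We claim that at most two classes occur.

Otherwise there are three divisors $D_1,D_2,D_3$ as above, of degree one and with disjoint supports. Identify $K$ with $\C$ as an abstract field. A real divisor $D$ of degree zero on a compact Riemann surface is the residue divisor of a unique form $\omega_D$ with simple poles and purely imaginary periods, and $\omega_D$ is compatible with pullback. The transforms of $D_1-D_i$ by the multiples of $a$ all have the same pullback to a common extension of any finitely many $L_{na}$. Hence $\omega_{D_1-D_i}$ is defined over every $L_{na}$. The ratio $\omega_{D_1-D_2}/\omega_{D_1-D_3}$ is then a nonconstant element of $\bigcap_{n\in\Z}L_{na}$. So $a$ is finitary, contrary to hypothesis.

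Let $b$ be a ray adjacent to $a$. Then $T_b$ commutes with $T_a$, and $T_{-b}$ with $T_{-a}$. So $T_{\pm a}$ and $T_{\pm b}$ preserve the $a$-fixed functions. The union of their supports is therefore preserved on passing from $y_\alpha$ to $y_{\alpha\pm a}$ or $y_{\alpha\pm b}$. Finally, $a$ and $b$ generate $\Lambda$.
\end{proof}

Until the proof of Theorem~\ref{thm:orbifold} we consider only places $v$ with $y_0\notin E$. Let $B$ be the finite set of $y\in C\smallsetminus E$ above which $LL_a/L$ ramifies for some ray $a$. If $\Delta(a)=1$, then the restriction of $T_a$ to $B\times B$ has spectral radius less than one. Otherwise the Perron--Frobenius theorem would give a nonzero $a$-fixed function supported in $B$. Put
\[
R(\beta,a,k)=\{v: y_{\beta+ia}\in B\text{ for }0\leq i\leq k\}.
\]
By \eqref{eq:chain}, there are constants $c$ and $\vartheta<1$ such that
\begin{equation}
\label{eq:run}
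\int_{R(\beta,a,k)}\sqrt{d\mu_\beta\,d\mu_{\beta+ka}}\leq c\,\vartheta^k\qquad\text{whenever }\Delta(a)=1.
\end{equation}

For a subgroup $I\leq I_0$ put $P(I)=\{\alpha\in\Lambda:I\subseteq I_\alpha\}$. This set $P$ has three properties.
\begin{itemize}
\item[(P1)] If $\alpha,\gamma\in P$, and $\beta-\alpha$ and $\gamma-\beta$ lie in one cone, then $\beta\in P$.
\item[(P2)] If $\alpha\in P$ and $\alpha+b\notin P$ for a ray $b$, then $y_\alpha\in B$.
\item[(P3)] If $\alpha\in P$, then $d\mu_0/d\mu_\alpha\leq[I_0:I]\,\Delta(\alpha)^{-1}$ at $v$.
\end{itemize}
The first follows from Lemma~\ref{lem:convex}, the second from $I_\alpha\not\subseteq I_{\alpha+b}$, and the third from \eqref{eq:RN}.

\begin{lemma}
\label{lem:ray}
Let $\cC=\N a+\N b$ be a cone with $\Delta(a)\geq1$. For almost every $v$ such that $[I_0:I_{\N a}]$ is finite, we have $I_\cC=I_{\N a}$.
\end{lemma}
\begin{proof}
Let $P=P(I_{\N a})$ and suppose that $\cC\not\subseteq P$. There is then an $h\geq0$ such that the row $hb+\N a$ lies in $P$ and the row $(h+1)b+\N a$ does not. By (P1), the second row meets $P$ in a finite set. By (P2), there is $\beta\in\cC$ with $\beta+ka\in P$ and $y_{\beta+ka}\in B$ for all $k\geq0$.

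Fix $\beta$ and a bound $e$ for $[I_0:I_{\N a}]$, and consider the set of such $v$. If $\Delta(a)>1$, then by (P3) its measure is at most $e\,\Delta(\beta+ka)^{-1}|B|$ for every $k$. If $\Delta(a)=1$, we apply (P3) at $\beta$ and at $\beta+ka$, and \eqref{eq:run} bounds its measure by $e\,\Delta(\beta)^{-1}c\,\vartheta^k$. In both cases the set is null, and there are countably many pairs $(\beta,e)$.
\end{proof}

\begin{lemma}
\label{lem:finite}
For some ray $a$ with $\Delta(a)\geq1$, the set $\{v:I_{\N a}\neq I_0\}$ has finite $\mu_0$-measure.
\end{lemma}
\begin{proof}
Let $P=P(I_0)$. For a ray $a$, let $X_n$ be the set of $v$ with $na\in P$ and $(n+1)a\notin P$. We must make $\sum_n\mu_0(X_n)$ converge. By (P2) and (P3) we have $\mu_0(X_n)\leq\Delta(a)^{-n}|B|$. So we are done unless $\Delta$ is trivial, which we now assume. Take any ray $a$, let $n\geq1$, and put $\alpha=na$ and $k=\lfloor n^{1/J}\rfloor$.

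We claim that for every $v\in X_n$ there are a ray $a_i$ and a point $\beta=\alpha+sa_i+s'a_{i+1}$, with $0\leq s,s'\leq n$, such that $\beta$ and $\beta+ka_i$ lie in $P$ and $v\in R(\beta,a_i,k)$. Granting this, (P3) and \eqref{eq:run} give $\mu_0(X_n)\leq J(n+1)^2c\,\vartheta^k$, which is summable.

Suppose that the claim fails for $v$, and that $\alpha+la_i\in P$ with $0\leq l\leq n$. We show by induction that
\[
\gamma_h:=\alpha+(l-hk)a_i+ha_{i+1}\in P\qquad\text{for }0\leq h\leq l/k.
\]
If $\gamma_h\in P$ and $h+1\leq l/k$, then by (P1) the points $\gamma_h-sa_i$ with $0\leq s\leq k$ lie in $P$. As the claim fails, for one of them the place $y_{\gamma_h-sa_i}$ is not in $B$. By (P2) we get $\gamma_h-sa_i+a_{i+1}\in P$, and then $\gamma_{h+1}\in P$ by (P1). One more use of (P1) gives $\alpha+\lfloor l/k\rfloor a_{i+1}\in P$.

Start from $a_i=-a$ and $l=n$, and repeat this step $J/2$ times. We obtain $\alpha+l'a\in P$ with $l'=\lfloor n/k^{J/2}\rfloor\geq1$. By (P1) this contradicts $v\in X_n$.
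\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orbifold}]
The rays with $\Delta(a)\geq1$ are consecutive and make up at least half of all rays. So the cones adjacent to them include an opposite pair $\cC$ and $-\cC$. We pass from one to the other across these rays, using Lemma~\ref{lem:ray} on both sides of each. This shows that, almost everywhere, either both $I_\cC$ and $I_{-\cC}$ have infinite index in $I_0$, or they are equal.

On each fiber of $y_0$ the two indices are independent random variables, by Lemma~\ref{lem:convex}. Being almost surely equal, they are almost surely equal to a constant $m(y_0)$. Since $I_\Lambda=I_\cC\cap I_{-\cC}$, we have $[I_0:I_\Lambda]=m(y_0)$ almost everywhere. Translating by $\alpha$ gives $[I_\alpha:I_\Lambda]=m(y_\alpha)$ almost everywhere.

Each place of $LL_\alpha$ has positive mass, so some $v$ above it satisfies both equalities. With $e$ and $e'$ as before, we get
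\[
m(y_0)/e=[I_0\cap I_\alpha:I_\Lambda]=m(y_\alpha)/e' .
\]
Put $m=\infty$ on $E$. By Lemma~\ref{lem:E} the condition for commensurability now holds at all places.

Finally, let $a$ be as in Lemma~\ref{lem:finite}. By the first paragraph, $I_{\N a}=I_0$ almost surely implies $I_\Lambda=I_0$. Thus every $y\notin E$ with $m(y)>1$ contributes $1$ to the measure of the set in Lemma~\ref{lem:finite}. There are only finitely many such $y$.
\end{proof}

\subsection{The appearance of the modular function}

We use three standard facts about lattices in $\operatorname{PSL}_2(\mathbb R)$; see~\cite[Chapter IX]{Ma} and~\cite{Mo}. A lattice is non-arithmetic exactly when its commensurator is a lattice. There are countably many arithmetic lattices up to conjugacy. Those which are not cocompact are commensurable with a conjugate of $\operatorname{PSL}_2(\Z)$, whose commensurator is $\operatorname{PGL}_2^+(\Q)$.

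\begin{proof}[Proof of Proposition~\ref{prop:binary}]
Let $\Lambda$ be generated by $\sigma$ and $\sigma_r$. We first find an invariant orbifold $(L,m)$. If no nonzero element is finitary, Theorem~\ref{thm:orbifold} provides one.

Otherwise, let $\rho\neq0$ stabilize a function field $L$, and let $\widetilde L$ be the union of all $\rho$-stable function fields. It is stable under $\Lambda$ and Galois over $L$. The branch locus of any $\rho$-stable finite extension of $L$ is $\rho$-stable, so it has at most two points by Lemma~\ref{lem:hyperbolic}. Hence $\widetilde L/L$ has at most two branch points, and its ramification indices define an invariant orbifold.

Suppose that $\chi>0$. The ramification indices of $L\,\sigma^nL/L$ divide $m$, so the Riemann--Hurwitz formula gives $[L\,\sigma^nL:L]\leq2/\chi$. Thus $\sigma$ is finitary.

Suppose that $\chi=0$. The orbifold has a finite \'etale cover which is $\Gm$ or an elliptic curve. Let $M$ be its function field. Then $M\,\sigma M$ defines a finite \'etale cover of both this group and its transform. The pullbacks of their invariant forms are therefore proportional, which gives an eigenform. In both cases $\Omega$ is exceptional by Lemma~\ref{lem:recognize}.

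Suppose that $\chi<0$. Identify $K$ with $\C$ abstractly and uniformize the orbifold by a lattice $\Gamma$. The orbifolds commensurable with $(L,m)$ correspond to the lattices commensurable with $\Gamma$. So $\Gamma$ is non-arithmetic exactly when one of these orbifolds has a function field contained in all the others. That orbifold would be $\sigma$-stable, contrary to Lemma~\ref{lem:hyperbolic}. Hence $\Gamma$ is arithmetic.

The criterion just used is algebraic, so every conjugate of $(L,m)$ under $\Aut(K)$ is arithmetic as well. The moduli point thus has a countable orbit and is defined over $\Q^{\alg}$. Write $L=KL^0$, where $(L^0,m)$ is an arithmetic orbifold over the field of constants $\C\subseteq K$. Finite \'etale covers of a hyperbolic orbifold, and isomorphisms between them, are unchanged by the extension from $\C$ to $K$. Therefore $L^0$ and $\sigma L^0$ are commensurable over $\C$.

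The $x$-adic valuation defines a place $y$ of $L^0$. It also defines a place of $L^0\sigma L^0$, whose images in the two factors both correspond to $y$ and whose ramification indices satisfy $e'=pe$. Since $m(y)/e=m(y)/e'$, we have $m(y)=\infty$. So $L^0$ has a cusp and is commensurable with the modular orbifold.

Let $\iota\in\Omega\smallsetminus K$ be the resulting modular invariant. It has a pole at the $x$-adic place, so $\iota=j(u)$ for some $u\in\Pu$ of positive valuation. Moreover, $\C(\iota)$ and $\C(\sigma\iota)$ are commensurable modular orbifolds, so $\Phi_n(\iota,\sigma\iota)=0$ for some $n$. The roots of $\Phi_n(j(u),Y)$ have the form $j(\zeta u^s)$, with $\zeta$ a root of unity and $s\in\Q_{>0}$. Hence $\sigma u=\zeta u^s$, and valuations give $s=p$.

Write $u=cx^k(1+w)$ with $w$ of positive valuation. Then $c=\zeta c^p$ and $1+\sigma w=(1+w)^p$. Thus $c$ is a root of unity, and comparing lowest terms shows that $w=0$. So $\iota=j(cx^k)$ is algebraic over $\C(j)$, and $\Omega=\Omega_j$.
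\end{proof}

\section{Examples of nonlinear Mahler equations}
\label{sec:examples}

The modular alternative does not occur for equations which can be solved for one of their two terms.

\begin{lemma}
\label{lem:explicit}
If $f\notin K$, and $\sigma f\in K(f)$ or $f\in K(\sigma f)$, then $f$ is not modular.
\end{lemma}
\begin{proof}
For $L=K(f)$ we have $[L\,\sigma^nL:L]=1$ for all $n>0$ or for all $n<0$. For $M=K(j)$ the degree $[M\,\sigma^nM:M]$ is the degree of $\Phi_{p^{|n|}}$ in either variable, which is unbounded. By \eqref{eq:compare}, $L$ and $M$ cannot lie in the same $\sigma$-curve.
\end{proof}

\begin{remark}
\label{rk:polynomial}
Exceptional equations are not disintegrated, since their solutions can be combined by cross-ratios or by the group law. On the other hand, an equation $\sigma y=P(y)$ with $P\in K[y]$ of degree at least two is disintegrated unless a linear change of variable over $K$ turns $P$ into a monomial or plus or minus a Chebyshev polynomial~\cite{MS}. So Theorem~\ref{thm:main} applies to the transcendental solutions of all the polynomial equations treated in~\cite{MNS}, for an integer base $p$.
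\end{remark}

\begin{example}
Let $f_p\in x\Z[[x]]$ be the solution of $f(x)=x+f(x)^2+f(x^p)$. If it were algebraic, then $K_0(f_p)$ would be $\sigma$-stable, and $f_p$ would be rational by Lemma~\ref{lem:base}. Its coefficients dominate the Catalan numbers, so it would have a pole of least modulus inside the unit disc. There $f_p(x^p)$ is regular, while $f_p-f_p^2-x$ is not. So $f_p\notin K$.

The series $g=\frac12-f_p$ satisfies $\sigma g=g^2+x+\frac14$. A linear change of variable leading to $y^2$ or $\pm(y^2-2)$ would be a scaling by some $a\in K^\times$ with $\sigma a=\pm a^2$ and $\sigma(a)(x+\frac14)\in\C$. No such $a$ exists. By Lemma~\ref{lem:explicit}, Remark~\ref{rk:polynomial}, and Corollary~\ref{cor:many}, the series $f_2,f_3,f_5,f_6,f_7,f_{10},\ldots$, indexed by the bases which are not perfect powers, are algebraically independent over $\C(x)$.
\end{example}

\section{The remaining case of exceptional equations}
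\label{sec:exceptional}

Fix a base $q$ independent from $p$ and put $\tau=\sigma_q$. For two bases we can dispense with all hypotheses on the first order equation.

\begin{theorem}
\label{thm:two}
A series of first order in base $p$ is $q$-algebraic if and only if it is modular.
\end{theorem}

Our input is the linear theorem quoted in the introduction.

\begin{fact}[{\cite[Section 4]{ADHW}}]
\label{fact:ADHW}
If $g\in\Pu$ satisfies a nontrivial linear $\sigma$-equation over $K_0$ and is $q$-algebraic, then $g\in K_0$.
\end{fact}

We need this over $K$, and the next lemma makes the descent possible. It combines the idea of working near $x=1$, from~\cite{SS}, with that of an expansive direction, from~\cite{BL}. Let $\Lambda$ be generated by $\sigma$ and $\tau$, and let $r_\alpha$ be the exponent of the substitution $\alpha\in\Lambda$.

\begin{lemma}
\label{lem:descent}
Let $\Omega\subseteq\Pu$ be algebraically closed, $\Lambda$-stable, and of finite transcendence degree over $K_0$. If $L$ is tidy over $K_0$, then $L_\Lambda\cap K=K_0$.
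\end{lemma}
\begin{proof}
Since $r_\alpha\neq1$ for $\alpha\neq0$, some cone has rays $a$ and $b$ with $r_a>1>r_b$. Lemma~\ref{lem:convex} gives $L_\beta\subseteq L_{\beta-na}L_{\beta+nb}$ for all $\beta$ and $n\geq0$. So for every $\eta>0$ the field $L_\Lambda$ is generated by the $L_\alpha$ with $r_\alpha<\eta$.

Let $z$ be a transcendence basis of $L/K_0$. Call an extension $v$ of $w_t$ to $\Omega$ \emph{Gaussian at $\alpha$} if the entries of $\alpha z$ are integral with algebraically independent residues. Let $F$ be the compositum of $L$ and its transforms under $\pm\sigma$ and $\pm\tau$. For suitable $N$, the extension $F/K_0(z)$ comes from a finite \'etale cover $Y$ of a dense open subset of the variety with coordinates $(x^{1/N},z)$. Shrinking this subset, we may assume that $(x^{1/N},\alpha z)$ is an \'etale map on $Y$ for each of the four transforms.

The open subset meets all but finitely many fibers of $x^{1/N}$. So there is $\epsilon>0$ with the following property. If $0<|t|<\epsilon$ and $v$ is an extension of $w_t$ which is Gaussian at $0$, then $v$ is unramified in $F/K_0(z)$ and is Gaussian at $\pm\sigma$ and $\pm\tau$.

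Let $t\neq0$ and let $w$ be any extension of $w_t$ to $K$. Put $S=\{\alpha:r_\alpha|t|<\epsilon\}$, choose $\alpha_0\in S$, and extend $w$ to a valuation $v$ of $\Omega$ which is Gaussian at $\alpha_0$. The set $S$ is connected by steps $\pm\sigma$ and $\pm\tau$. Since $w_t\circ\alpha=w_{r_\alpha t}$, the property above applies at each point of $S$ in turn. We find that $v$ is Gaussian throughout $S$ and unramified in $L_S=L_\Lambda$ over $K_0(\alpha_0z)$. The Gaussian extension does not enlarge the value group of $w_t$. Hence $w$ is unramified in $L_\Lambda\cap K$, and Lemma~\ref{lem:base} applies.
\end{proof}

\begin{prop}
\label{prop:linear}
If $g\in\Pu$ satisfies a nontrivial linear $\sigma$-equation over $K$ and is $q$-algebraic, then $g\in K$.
\end{prop}
\begin{proof}
The $K$-span $V$ of the $\sigma^ig$, $i\in\Z$, has finite dimension. Let $\Omega$ be the algebraic closure of the field generated over $K$ by the $\Lambda$-orbit of $g$. It has finite transcendence degree and consists of $q$-algebraic series. Let $L$ be tidy over $K_0$ and put $G=\Gal(\Omega/L_\Lambda)$. This compact group is normalized by $\sigma$, and $V$ has a finite orbit under it. So $W=\sum_{u\in G}uV$ is finite-dimensional over $K$ and $\sigma$-stable.

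Each coefficient of the minimal polynomial of $g$ over $L_\Lambda$ lies in $W^k\cap L_\Lambda$ for some $k$, where $W^k$ is the $K$-span of the $k$-fold products. By Lemma~\ref{lem:descent}, $L_\Lambda$ is linearly disjoint over $K_0$ from the Galois extension $K$. Thus $W^k\cap L_\Lambda$ is a finite-dimensional $\sigma$-stable $K_0$-space. By Fact~\ref{fact:ADHW} it lies in $K_0$. Hence $g\in K$.
\end{proof}

\begin{prop}
\label{prop:exceptional}
No exceptional series is $q$-algebraic.
\end{prop}
\begin{proof}
Suppose that an exceptional $\sigma$-curve consists of $q$-algebraic series, and let $g$ be as in Definition~\ref{def:exceptional}.

\emph{Case} (E1). Put $\cJ=d(\sigma g)/dg=(AD-BC)/(Cg+D)^2$. Write $\cJ=c^{-1}x^su$ with $c\in\C^\times$ and $u-1$ of positive valuation. Then
\[
y=x^{s/(p-1)}\prod_{i\geq0}\sigma^i(u)^{-1}\in\Pu
\]
satisfies $\sigma y=c\cJ y$. The series $\tau^ig$ are dependent. Lemma~\ref{lem:disintegration}(1), applied to a minimal dependent subfamily, gives $i\neq k$ and a nonzero $q$-algebraic $\kappa$ with $\sigma(\kappa)\,\tau^i\cJ=\kappa\,\tau^k\cJ$. Then $\kappa\,\tau^iy/\tau^ky$ is fixed by $\sigma$, so it is constant. It follows that $y$ is $q$-algebraic.

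The $K$-span of $1/y$, $g/y$, and $g^2/y$ is $\sigma$-stable. By Proposition~\ref{prop:linear} it lies in $K$. Hence $g\in K$, a contradiction.

\emph{Case} (E2). Let $\omega_H$ be a nonzero invariant form on $H$ over $\C$, the usual one if $H=\Gm$. We now take differentials with respect to $x$. Put $\eta=g^*\omega_H\in\Pu\,dx$ and $W=\{c^*\omega_H:c\in H(K)\}\subseteq K\,dx$. Since $H(K)$ is divisible, $W$ is a $\Q$-vector space. We have
\[
\sigma\eta-\lambda\eta\in W,
\]
where $\lambda\in\C^\times$ is defined by $\phi^*\omega_H=k\lambda\,\omega_H$. Note that $\lambda W=W$, and that $\lambda\in\Q$ if $H=\Gm$. The series $x\eta/dx$ is $q$-algebraic and satisfies a linear $\sigma$-equation over $K$. So $\eta\in K\,dx$ by Proposition~\ref{prop:linear}.

The stabilizer in $\Gal(K/K_0)$ of the class of $\eta$ modulo $W$ is open and normalized by $\sigma$. By Lemma~\ref{lem:base} it is the whole group. Averaging $\eta$ over its conjugates and translating $g$ by a point of $H(K)$, we may assume that $\eta\in K_0\,dx$. Taking traces then shows that $\sigma\eta-\lambda\eta$ is a rational multiple of $c^*\omega_H$ for some $c\in H(K_0)$. It is zero if $H$ is elliptic, and it has only simple poles with rational residues if $H=\Gm$.

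Regard $\eta$ as a rational form in $x_1=x^{1/N}$. If $H$ is elliptic, call every pole of $\eta$ \emph{bad}. If $H=\Gm$, call a pole bad unless it is simple with rational residue. The finite set of bad points of $\C^\times$ equals its preimage under $x_1\mapsto x_1^p$, so it is empty. The origin is not bad, because $g$ is a Puiseux point of $H$. At infinity the pole is at most simple, since otherwise $\sigma\eta$ would have a pole of larger order than $\eta$. By the residue theorem, infinity is not bad either.

Thus $\eta=0$ in the elliptic case, and $\eta$ is a rational multiple of the logarithmic differential of a rational function if $H=\Gm$. In both cases $g\in H(K)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Modular series are $q$-algebraic because $\Phi_q(j,\tau j)=0$. Conversely, let $f$ be of first order and $q$-algebraic. It is not exceptional, by Proposition~\ref{prop:exceptional}. The $\sigma$-curves $\tau^i\Omega_f$ are dependent, so by Lemmas~\ref{lem:disintegration} and~\ref{lem:recognize} two of them coincide. Proposition~\ref{prop:binary} now shows that $f$ is modular.
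\end{proof}

\begin{cor}
Let $f\in\C((x))$ satisfy $f(x^p)=R(x,f(x))$ or $f(x)=R(x,f(x^p))$ for a rational function $R$. If $f$ satisfies an algebraic Mahler equation in a base independent from $p$, then $f$ is rational.
\end{cor}
\begin{proof}
Theorem~\ref{thm:two} and Lemma~\ref{lem:explicit} give $f\in K$. One of the fields $K_0(f)$ and $\sigma(K_0(f))$ contains the other, and they have the same degree over $K_0$. By Lemma~\ref{lem:base}, $f\in K_0\cap\C((x))=\C(x)$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:two} fails if both equations may have higher order. The discriminant $D(x)=x\prod_{n\geq1}(1-x^n)^{24}$ is transcendental over $\C(x,j)$. It is nevertheless $q$-algebraic for every $q$, since $D(x^q)/D(x)$ is algebraic over $\C(j)$. We do not know a classification for two equations of arbitrary order. Nor have we extended Theorem~\ref{thm:main} to exceptional series.
\end{remark}

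\end{document}
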